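\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\ve{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The halfspace theorem for embedded surfaces of constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M\subset\R^3$ be a connected, properly embedded surface of constant mean curvature $H>0$ that lies in a halfspace. We prove that $M$ is symmetric about a plane parallel to the boundary of the halfspace, and that each half of $M$ is a graph of height at most $1/H$ over this plane. Nothing is assumed about the topology, curvature or area growth of $M$. It follows that the closed convex hull of a connected, properly embedded surface of nonzero constant mean curvature is a round ball, a round solid cylinder, a slab or $\R^3$. The proof constructs a nonnegative, divergence free stress on the set of centers of the maximal balls inscribed in $M$.
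\par\vspace{.17cm}
\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 53C42, 35B06.

\noindent{\it Key words and phrases:} Constant mean curvature, halfspace theorem, Calabi-Yau problem, Alexandrov symmetry, maximal ball, convex hull.
\end{abstract}

\section{Introduction.}

The Calabi-Yau problem asks which regions of $\R^3$ can contain a complete minimal surface, the basic cases being a ball and a halfspace. For embedded surfaces, the positive answers come in two steps. First one shows that completeness forces properness. This was done by Colding and Minicozzi~\cite{cm} for finite topology, by Meeks and Rosenberg~\cite{mr} for positive injectivity radius, and by Meeks, P\'erez and Ros~\cite{mpr} for finite genus and countably many ends. Then one applies the Halfspace Theorem of Hoffman and Meeks~\cite{hm}, which needs no topological hypothesis: a connected, proper minimal surface in a halfspace is a plane.

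The same program makes sense for surfaces of constant mean curvature $H>0$, which we call {\it $H$-surfaces}. Meeks and Tinaglia~\cite{mt2} carried out the first step for finite topology and for positive injectivity radius. The second step has been missing, and it is the subject of this paper.

A halfspace contains many properly embedded $H$-surfaces. Besides spheres and Delaunay unduloids, there are the doubly periodic surfaces of Lawson~\cite{la} and surfaces that Kapouleas~\cite{ka} builds along planar graphs. These examples have a plane of {\it Alexandrov symmetry}: a plane of reflective symmetry, such that the part of the surface on each side is a graph over an open subset of it. The expected replacement for the Halfspace Theorem is therefore the following statement; see Ros and Rosenberg~\cite{rr} for this problem.

\begin{conjecture}[Halfspace Conjecture for $H$-surfaces]\label{conj}
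A connected, properly embedded $H$-surface contained in a halfspace of $\R^3$ has a plane of Alexandrov symmetry parallel to the boundary of the halfspace.
\end{conjecture}

The reflection method of Alexandrov~\cite{al} proves Conjecture~\ref{conj} for compact surfaces, and for doubly periodic ones with compact quotient. Building on work of Meeks~\cite{me}, Korevaar, Kusner and Solomon~\cite{kks} extended the method to cylindrically bounded surfaces and to surfaces of finite topology. Under a curvature bound, Meeks and Tinaglia~\cite{mt1} obtained Alexandrov symmetry for certain limits of translates of the surface. In general the first contact between the surface and its reflection may occur at infinity, where neither curvature nor area is controlled. As far as we know, the conjecture was open even for surfaces of bounded curvature in a slab.

Our first theorem proves it in full.

\begin{theorem}\label{main}
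Let $M\subset\{x_3\geq0\}$ be a connected $H$-surface, properly embedded in $\R^3$. Then $M$ has a horizontal plane of Alexandrov symmetry. Every point of $M$ is at distance at most $1/H$ from this plane, and this distance is attained only if $M$ is a round sphere.
\end{theorem}

Theorem~\ref{main} follows from the case $n=2$, $k=1$ of the next result. Both are proved in Section~\ref{sec5}. The mean curvature is the average of the principal curvatures, and the {\it mean convex side} of $M$ is the component of its complement into which the mean curvature vector points.

\begin{theorem}\label{general}
Let $M\subset\R^{n+1}$, $n\geq2$, be a connected, properly embedded hypersurface of constant mean curvature $H>0$, with mean convex side $W$. Suppose that $M$ lies in the intersection of $k\geq n-1$ halfspaces with linearly independent normal vectors. Then there is an affine subspace $L$ of dimension $n+1-k$, orthogonal to these vectors, such that:
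\begin{enumerate}
\item $W$ is a union of open balls with centers on $L$ and radii at most $1/H$.
\item $M$ is invariant under every isometry of $\R^{n+1}$ that fixes $L$ pointwise.
\end{enumerate}
\end{theorem}

\begin{remark}
The tori of Wente~\cite{we} show that embeddedness cannot be dropped from these theorems. Properness is a hypothesis throughout, except in Corollary~\ref{complete}. In particular, we do not decide whether complete embedded $H$-surfaces of finite genus are proper.
\end{remark}

We do not use the reflection method. Theorem~\ref{general} rests on a conservation law, valid for every properly embedded hypersurface of constant mean curvature $H>0$. Its statement requires a definition.

\begin{definition}\label{center}
Given $y\in W$, choose among all balls $\B(a,r)\subset W$ the one that maximizes $r^2-|y-a|^2$. It exists and is unique, see Section~\ref{sec2}. We denote its center by $c(y)$ and its radius by $\rho(y)$, and we call $c\colon W\to W$ the {\it center map}.
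\end{definition}

\begin{theorem}\label{stress}
Let $M\subset\R^{n+1}$ be a connected, properly embedded hypersurface of constant mean curvature $1$, with mean convex side $W$. There exist a constant $C=C(n)$ and a field $T$ of symmetric matrices on $W$, integrable on bounded subsets of $W$, with the following properties.
\begin{enumerate}
\item The center map is locally Lipschitz. Its differential $G=Dc$ is symmetric and nonnegative, and $\int_{c^{-1}(B)}(1+\tr G)\leq C$ for every unit ball $B$.
\item $T\geq0$ and $\ker T=\ker G$ almost everywhere.
\item For every compactly supported $C^1$ vector field $Y$ on $\R^{n+1}$,
\[
\int_W\tr\big(T\,DY(c)\big)=0.
\]
\item Let $\Theta$ be a compactly supported $C^1$ field of symmetric matrices on $\R^{n+1}$ such that $\tr\Theta\geq\langle\Theta e,e\rangle$ for all unit vectors $e$. Then
\[
\int_W\tr\big(T\,\Theta(c)\big)\geq-C\int_W\big(|\Theta(c)|+|D\Theta(c)|\big)(1+\tr G).
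\]
\end{enumerate}
\end{theorem}

\begin{remark}
Items 2 and 3 say that the set of centers behaves like a web under tension in equilibrium. For the cylinder of radius $\frac12$ in $\R^3$, the web is the axis and its tension is $\frac\pi2$, which is the force of the cylinder in the sense of~\cite{kks}. If $M$ is compact, then item 3 with $Y(x)=x$ near $\overline W$ gives $T=0$. Thus $c$ is constant, and we recover Alexandrov's theorem. Item 4 is what allows us to work without area bounds.
\end{remark}

Several ingredients have earlier sources. The fibers of the center map are the cells of the decomposition of a domain by maximal balls, due to Thurston and to Kulkarni and Pinkall~\cite{kp}. Inscribed balls also underlie the work of Andrews~\cite{an} and Brendle~\cite{br}. Proposition~\ref{lip} follows the pattern of the estimates for convex envelopes of Alvarez, Lasry and Lions~\cite{all}. The integration by parts in Section~\ref{sec4} is of the type used by Reilly~\cite{re} and Ros~\cite{ro} for compact hypersurfaces. The test function of Section~\ref{sec5} is modeled on the superharmonic function $\log r-x_3^2$ of Collin, Kusner, Meeks and Rosenberg~\cite{ckmr}.

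Theorem~\ref{general} determines which convex regions of $\R^3$ confine a properly embedded $H$-surface, and it has consequences for the conformal type. The next two results are proved in Section~\ref{sec6}.

\begin{corollary}\label{hull}
Let $M\subset\R^3$ be a connected, properly embedded $H$-surface whose closed convex hull is not $\R^3$. Then one of the following holds:
\begin{enumerate}
\item The hull is a round ball, and $M$ is a sphere.
\item The hull is a round solid cylinder, and $M$ is a cylinder or an unduloid.
\item The hull is a slab of width at most $2/H$, and its middle plane is a plane of Alexandrov symmetry of $M$.
\end{enumerate}
In all three cases, $M$ has at most quadratic area growth and is recurrent for Brownian motion.
\end{corollary}

\begin{corollary}\label{complete}
Theorem~\ref{main} and Corollary~\ref{hull} hold for connected, complete, embedded $H$-surfaces that have finite topology or positive injectivity radius.
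\end{corollary}

\section{Preliminaries on the maximal balls of a domain.}\label{sec2}

We write $\B(a,r)$ for the open ball of center $a$ and radius $r$. The differential of a vector field $X$ is the matrix with entries $(DX)_{ij}=\partial_jX_i$.

{\bf From now on, $M\subset\R^{n+1}$ is a connected, properly embedded hypersurface without boundary, scaled so that $H=1$.}

The complement of $M$ has two components. Let $W$ be the mean convex one, let $\nu$ be the unit normal of $M$ pointing into $W$, and let $S=-d\nu$. Then $\tr S=n$, and for every compactly supported smooth vector field $X$,
\begin{equation}\label{first}
\int_M\dv_MX=-n\int_M\langle X,\nu\rangle=n\int_W\dv X.
\end{equation}

Suppose that $\B(a,r)\subset W$ and $p\in M\cap\partial\B(a,r)$. Then $a=p+r\nu(p)$, and the restriction of $\frac12|\cdot-a|^2$ to $M$ has a minimum at $p$. Its Hessian there is
\begin{equation}\label{Q}
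Q=I-rS_p\geq0\ \mbox{ on }T_pM,\qquad\mbox{with }\ \tr Q=n(1-r).
\end{equation}
In particular, the function $d(a)=\mathrm{dist}(a,\R^{n+1}-W)$ is at most $1$. For $y\in\R^{n+1}$, define
\begin{equation}\label{f}
f(y)=\max_{a\in\R^{n+1}}\tfrac12\big(d(a)^2-|y-a|^2\big),\qquad\Phi(y)=f(y)+\tfrac12|y|^2.
\end{equation}
Then $f\geq\frac12d^2$, and $f=0$ outside $W$. The function $\Phi$ is a maximum of affine functions, so it is convex on $\R^{n+1}$. Every maximizer $a$ in (\ref{f}) is a subgradient of $\Phi$ at $y$ and satisfies $|a-y|\leq1$.

\begin{lemma}\label{cell}
For $y\in W$, the maximizer $c=c(y)$ in (\ref{f}) is unique. If $\rho=d(c)$, then
\[
y=\sum_{i=0}^lt_ip_i,\qquad t_i>0,\quad\sum t_i=1,
\]
for some $l\geq1$ and some affinely independent points $p_0,\dots,p_l\in M\cap\partial\B(c,\rho)$.
\end{lemma}

\begin{proof}
Let $c$ be a maximizer. Then $\rho>0$ because $f(y)>0$. Let $\Gamma=M\cap\partial\B(c,\rho)$. The function
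\[
a\mapsto d(a)^2-|y-a|^2=\min_{p\notin W}\big(|p|^2-|y|^2+2\langle y-p,a\rangle\big)
\]
has one-sided derivative $2\min_{p\in\Gamma}\langle y-p,e\rangle$ at $c$ in the direction $e$. This is nonpositive for every $e$, so $y$ lies in the convex hull of $\Gamma$. Carath\'eodory's theorem gives the points $p_i$, and $l\geq1$ since $y\notin M$.

Let $c'$ be another maximizer and $\rho'=d(c')$. The affine function
\[
p\mapsto(|p-c'|^2-\rho'^2)-(|p-c|^2-\rho^2)
\]
is nonnegative at each $p_i$ and vanishes at $y$. Hence it vanishes at each $p_i$. The spheres $\partial\B(c,\rho)$ and $\partial\B(c',\rho')$ are thus both tangent to $M$ at $p_0$ and both pass through $p_1$, so they coincide.
\end{proof}

By uniqueness, $c$ and $\rho$ are continuous on $W$. Hence $\Phi$ is $C^1$ on $W$, with $\nabla\Phi=c$. We define on $W$
\[
v(y)=\frac{c(y)-y}{\rho(y)},\qquad P=I-v\otimes v,
\]
and record three properties.
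\begin{enumerate}[({A}1)]
\item $\nabla f=\rho v$ and $2f=\rho^2(1-|v|^2)$. In particular, $P\geq(1-|v|^2)I>0$.
\item On each bounded subset of $W$, $\rho$ is bounded away from zero. Indeed, $c(y)$ stays in a bounded set and has at least two nearest points on $M$, so it lies outside a tubular neighborhood of $M$.
\item $v$ extends continuously to $\overline W$, with $v=\nu$ on $M$. Indeed, let $y_j\to p\in M$. By (A2), any subsequential limit of the balls $\B(c(y_j),\rho(y_j))$ is a ball in $W$ of radius $r>0$ with $p$ on its boundary. Its center must be $p+r\nu(p)$.
\end{enumerate}

\section{The center map is locally Lipschitz.}\label{sec3}

The next proposition carries the information in (\ref{Q}) from $M$ to the interior of $W$.

\begin{proposition}\label{lip}
The map $c$ is locally Lipschitz in $W$. Almost everywhere in $W$, the matrix $G=Dc=D^2\Phi\geq0$ satisfies
\begin{equation}\label{delta}
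\delta:=n(1-\rho)-\tr(PG)\geq0.
\end{equation}
\end{proposition}

\begin{proof}
Fix $y\in W$. In this proof $c,\rho,v,P$ denote the values at $y$, and $p_i,t_i$ are as in Lemma~\ref{cell}. We will find a quadratic upper bound for $\Phi$ at $y$.

Let $E$ be the linear span of the vectors $p_i-p_0$, and let $m$ be the orthogonal projection of $v$ to $E^\perp$. Then $|m|<1$. Since $\nu(p_i)-v=(y-p_i)/\rho\in E$, we have
\[
\nu(p_i)=m+e_i,\qquad e_i\in E,\quad|e_i|^2=1-|m|^2.
\]
In particular, $e_i$ is transverse to $M$ at $p_i$. For small $\xi\in E^\perp$, the line $p_i+\xi+\R e_i$ therefore meets $M$ near $p_i$ at a point $p_i(\xi)$ that depends smoothly on $\xi$. The differential of this map at $\xi=0$ is
\[
\tau_i(\xi)=\xi-\frac{\langle m,\xi\rangle}{1-|m|^2}\,e_i\in T_{p_i}M.
\]
If $P_0$ denotes the endomorphism $I-m\otimes m$ of $E^\perp$, then
\begin{equation}\label{iso}
|\tau_i(\xi)|^2=|\xi|^2+\frac{\langle m,\xi\rangle^2}{1-|m|^2}=\langle P_0^{-1}\xi,\xi\rangle.
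\end{equation}
Let $Q_i=I-\rho S_{p_i}$, and define a symmetric matrix $A\geq0$ by
\[
\langle A(\xi+e),\xi+e\rangle=\sum_it_i\langle Q_i\tau_i(\xi),\tau_i(\xi)\rangle,\qquad\xi\in E^\perp,\ e\in E.
\]

The function $\widetilde\Phi=f+\frac12(|\cdot-c|^2-\rho^2)$ differs from $\Phi$ by an affine function. It vanishes at $y$ together with its gradient, and it equals $\frac12(|\cdot-c|^2-\rho^2)$ on $M$. For small $\xi$, the points $p_i(\xi)$ form an affine basis of $y+\xi+E$. So for small $e\in E$ we can write $y+\xi+e=\sum t_i'p_i(\xi)$, where $\sum t_i'=1$ and $t_i'\to t_i>0$ as $(\xi,e)\to0$. Convexity now gives
\begin{equation}\label{upper}
0\leq\widetilde\Phi(y+\xi+e)\leq\sum_it_i'\,\widetilde\Phi(p_i(\xi))=\tfrac12\langle A(\xi+e),\xi+e\rangle+o(|\xi+e|^2).
\end{equation}

We next estimate $A$. Take an orthonormal basis $\{u_j\}$ of $E^\perp$ and put $\xi_j=P_0^{1/2}u_j$. By (\ref{iso}), for each $i$ the vectors $\tau_i(\xi_j)$ are orthonormal in $T_{p_i}M$. Since $A$ vanishes on $E$, we get from (\ref{Q}) that
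\begin{equation}\label{trace}
\tr(PA)=\sum_j\langle A\xi_j,\xi_j\rangle\leq\sum_it_i\tr Q_i=n(1-\rho).
\end{equation}
By (A1), this implies $A\leq n(1-|v|^2)^{-1}I$.

On a closed ball in $W$, choose a constant $\Lambda>n(1-|v|^2)^{-1}$. By (\ref{upper}), the lower symmetric second derivative of $\frac\Lambda2|\cdot|^2-\Phi$ is positive at every point of this ball and in every direction. Hence this function is convex there. As $\Phi$ is also convex, $\nabla\Phi=c$ is locally Lipschitz. Finally, at any point where $c$ is differentiable, (\ref{upper}) gives $G\leq A$, and (\ref{delta}) follows from (\ref{trace}).
\end{proof}

\section{The proof of Theorem~\ref{stress}.}\label{sec4}

We first complete the proof of item 1. Since $|c(y)-y|\leq1$, we have $c^{-1}(\B(a,1))\subset\B(a,2)$. Let $\varphi\geq0$ be a smooth function supported in $\B(a,3)$, equal to $1$ on $\B(a,2)$, with $|\nabla\varphi|\leq2$. The Laplacian of the convex function $\Phi$ is a nonnegative measure on $\R^{n+1}$, with density $\tr G$ in $W$. Also, $|\nabla\Phi(y)-y|\leq1$ almost everywhere. Therefore
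\[
\int_{W\cap\B(a,2)}\tr G\leq-\int_{\R^{n+1}}\langle\nabla\varphi,\nabla\Phi-a\rangle\leq C(n).
\]
This proves item 1. It also shows that $G$ is integrable on all bounded subsets of $W$, including those that reach $M$.

\subsection{Definition of the stress.}

Differentiating the identities $\rho^2=2f+|\nabla f|^2$ and $\rho v=c-y$, we obtain
\[
\nabla\rho=Gv,\qquad\rho\,Dv=PG-I.
\]
We define
\begin{equation}\label{T}
\Sigma=Dv-(\dv v+n)I=\frac{PG+\delta I}{\rho},\qquad T=G\Sigma=\frac{GPG+\delta G}{\rho}.
\end{equation}
The matrix $T$ is symmetric. The nonnegative matrix $G^{1/2}PG^{1/2}$ is bounded above by its trace times $I$, so $GPG\leq\tr(PG)\,G$. Together with (A1) and (\ref{delta}), this gives
\begin{equation}\label{bounds}
(1-|v|^2)\,G^2\leq\rho\,T\leq n\,G.
\end{equation}
Item 2 follows. By (A2), the fields $Dv$, $\Sigma$ and $T$ are integrable on bounded subsets of $W$.

\subsection{Integration by parts up to $M$.}

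Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\ve>0$, let
\[
\chi_\ve=\chi(f/\ve),\qquad\omega_\ve=\ve^{-1}\chi'(f/\ve)\geq0,\qquad\mbox{so that }\ \nabla\chi_\ve=\omega_\ve\,\rho v.
\]

\begin{lemma}\label{parts}
Let $X$ be a bounded, locally Lipschitz vector field on $W$ with bounded support. If $\tr(\Sigma\,DX)$ is integrable, then $\int_W\tr(\Sigma\,DX)=0$.
\end{lemma}

\begin{proof}
{\bf Suppose first that $X$ is smooth and compactly supported in $\R^{n+1}$.} The field $Z=(DX)v-(\dv X)v$ is continuous on $\overline W$ by (A3), and it is locally Lipschitz in $W$. Its divergence is the integrable function
\[
\dv Z=\tr(Dv\,DX)-\dv v\,\dv X=\tr(\Sigma\,DX)+n\dv X.
\]
On $M$ we have $-\langle Z,\nu\rangle=\dv_MX$. The divergence theorem and (\ref{first}) give the lemma in this case. By mollification, the lemma also holds for Lipschitz fields with compact support in $W$.

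{\bf Now let $X$ be arbitrary.} We apply the last sentence to $\chi_\ve X$. Using (\ref{T}) and $Pv=(1-|v|^2)v$, we find
\begin{equation}\label{cut}
\int_W\chi_\ve\tr(\Sigma\,DX)=-\int_W\omega_\ve(1-|v|^2)\langle Gv,X\rangle-\int_W\omega_\ve\,\delta\,\langle v,X\rangle.
\end{equation}
The function $\omega_\ve(1-|v|^2)=2f\omega_\ve/\rho^2$ tends to zero pointwise in $W$ as $\ve\to0$. By (A2), it is bounded on the support of $X$, uniformly in $\ve$. Since $G$ is integrable there, the first term on the right of (\ref{cut}) tends to zero.

To treat the second term, let $\widetilde\nu$ be a smooth extension of $\nu$ to $\R^{n+1}$, and let $\varphi\geq0$ be smooth with compact support. Apply (\ref{cut}) to the field $\varphi\widetilde\nu$. The left side tends to zero by the first case, so
\[
\int_W\omega_\ve\,\delta\,\varphi\,\langle v,\widetilde\nu\rangle\to0.
\]
Where $\omega_\ve\neq0$ we have $d^2\leq2f\leq4\ve$. Hence (A3) shows that $\langle v,\widetilde\nu\rangle\geq\frac12$ on the support of $\omega_\ve\varphi$ when $\ve$ is small. As $\delta\geq0$, we conclude that $\omega_\ve\delta\to0$ in $L^1$ on every bounded subset of $W$. The second term in (\ref{cut}) therefore tends to zero for the given field $X$, which finishes the proof.
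\end{proof}

\subsection{Proof of items 3 and 4.}

For item 3, take $X=Y(c)$ in Lemma~\ref{parts}. Then $DX=DY(c)\,G$, and so $\tr(\Sigma\,DX)=\tr(T\,DY(c))$.

For item 4, take $X(y)=\Theta(c)(c-y)$. We compute
\[
\tr(\Sigma\,DX)=\tr(T\,\Theta(c))-\tr(\Sigma\,\Theta(c))+\rho\sum_{i,j,l}T_{ij}\,(\partial_i\Theta_{jl})(c)\,v_l.
\]
All three terms are integrable. By (\ref{bounds}), the last one is at most $C|D\Theta(c)|\tr G$ in absolute value. In view of Lemma~\ref{parts}, it suffices to prove item 4 with $\Sigma$ in place of $T$.

Let $Z=\Theta(c)v-(\tr\Theta(c))v$. The first expression for $\Sigma$ in (\ref{T}) gives
\[
\big|\tr(\Sigma\,\Theta(c))-\dv Z\big|\leq C\big(|\Theta(c)|+|D\Theta(c)|\tr G\big).
\]
Finally, the hypothesis on $\Theta$ yields
\[
\int_W\dv Z=\lim_{\ve\to0}\int_W\chi_\ve\dv Z=\lim_{\ve\to0}\int_W\omega_\ve\,\rho\,\big(|v|^2\tr\Theta(c)-\langle\Theta(c)v,v\rangle\big)\geq0.
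\]
This proves item 4, and with it Theorem~\ref{stress}.\qed

\section{The proofs of Theorems~\ref{main} and~\ref{general}.}\label{sec5}

Suppose that $M$ lies in $n-1$ closed halfspaces with linearly independent normals. Since $W$ contains no ball of radius greater than $1$, it lies in these halfspaces as well. Write the points of $\R^{n+1}=\R^2\times\R^{n-1}$ as $(x,z)$, where the second factor is spanned by the normals, and let $\Pi$ be the orthogonal projection to that factor. Then
\[
W\subset\R^2\times K,\qquad K=\{z\mid\ell_i(z)\geq0,\ i=1,\dots,n-1\},
\]
where the $\ell_i$ are affine functions with independent gradients. Our aim is to show that the nonnegative function
\[
\sigma=\tr(T\,\Pi)
\]
vanishes. We will use the following auxiliary functions.
\begin{enumerate}[(B1)]
\item $\psi(z)=\sum_i\log(1+\ell_i(z))$. It is nonnegative, proper and strictly concave on $K$. For each $t>0$ there is $\alpha=\alpha(t)\in(0,1)$ such that $-D^2\psi\geq\alpha\,\Pi$ on $K\cap\{\psi\leq t\}$.
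\item $g\geq0$ and $w\in(0,1]$ are smooth functions of $x$, with $g=\log|x|$ and $w=|x|^{-2}$ for $|x|\geq2$.
\item $b\geq0$ is a smooth, compactly supported function of $x$, with $bI\geq D^2g$ for $|x|\leq2$.
\end{enumerate}

In the integrals of this section, the variable is $y\in W$. Functions defined on $\R^2\times K$, and their derivatives, are evaluated at $c(y)$. Our test fields are defined near $\R^2\times K$, and their restrictions to $\R^2\times K$ have compact support. Multiplying by a cutoff function of $z$ that equals $1$ near $K$ makes them admissible in Theorem~\ref{stress}, and does not change the integrals.

\begin{assertion}\label{growth}
For each $s>0$ there is $C_s$ such that for all $\lambda\geq1$,
\[
\int_{\{\psi\leq s,\ g\leq\lambda\}}\langle T\nabla g,\nabla g\rangle\leq C_s\lambda^2.
\]
\end{assertion}

\begin{proof}
Let $t=s+2$ and $F(u)=\max\{t-u,0\}^4$, so that $F'\leq0\leq F''$. For $0<\ve\leq\alpha/2$, put $h=\psi+\ve g$. The constants $C$ below may depend on $M$ and $t$, but not on $\ve$. Item 3 of Theorem~\ref{stress}, applied to $Y=\nabla(F\circ h)$, and (B1) give
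\begin{equation}\label{energy}
\int F''(h)\langle T\nabla h,\nabla h\rangle+\alpha\int|F'(h)|\,\sigma\leq\ve\int|F'(h)|\tr(T\,D^2g).
\end{equation}

To bound the right side, consider
\[
\Theta=|F'(h)|\,\big(-D^2g+w\,\Pi+bI\big).
\]
For $|x|\leq2$, this matrix is nonnegative. For $|x|\geq2$, the matrix $-D^2g+w\Pi$ has the eigenvalue $-w$ once and the eigenvalue $w$ with multiplicity $n$. Its trace $(n-1)w$ is thus at least its largest eigenvalue. So $\Theta$ satisfies the hypothesis of item 4 of Theorem~\ref{stress}.

On $\R^2\times K$ we have $|\Theta|+|D\Theta|\leq Cw$, and $\Theta$ vanishes outside $\{\psi\leq t,\ g\leq t/\ve\}$. For $R\geq2$, the part of this set where $R\leq|x|\leq2R$ is covered by $CR^2$ unit balls. By item 1 of Theorem~\ref{stress}, it contributes at most $C$ to $\int w\,(1+\tr G)$. Only $C/\ve$ dyadic values of $R$ occur. Hence item 4 gives $\int\tr(T\Theta)\geq-C/\ve$. Since $w\leq1$ and $T$ is integrable on bounded sets, we deduce that
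\[
\int|F'(h)|\tr(T\,D^2g)\leq\int|F'(h)|\,\sigma+\frac C\ve.
\]
Substituting in (\ref{energy}), we obtain
\begin{equation}\label{energy2}
\int F''(h)\langle T\nabla h,\nabla h\rangle+\frac\alpha2\int|F'(h)|\,\sigma\leq C.
\end{equation}

On $\{\psi\leq s,\ g\leq1/\ve\}$ we have $h\leq t-1$, so $F''(h)\geq1$ and $|F'(h)|\geq1$ there. Moreover, $T\geq0$ implies
\[
\ve^2\langle T\nabla g,\nabla g\rangle\leq2\langle T\nabla h,\nabla h\rangle+2\langle T\nabla\psi,\nabla\psi\rangle\leq2\langle T\nabla h,\nabla h\rangle+C\sigma.
\]
Thus (\ref{energy2}) proves the assertion for $\lambda=1/\ve\geq2/\alpha$. Smaller values of $\lambda$ are covered by increasing $C_s$.
\end{proof}

\begin{assertion}\label{zero}
$\sigma=0$ almost everywhere in $W$.
\end{assertion}

\begin{proof}
Fix $t>0$, and again let $F(u)=\max\{t-u,0\}^4$. Choose a smooth function $\zeta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set
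\[
\varphi_N=\frac1N\sum_{j=1}^N\zeta(2^{-j}g).
\]
These functions have compact support in $x$ and tend to $1$ pointwise. At each point, at most one summand has nonzero gradient. So Assertion~\ref{growth} gives
\[
\int_{\{\psi\leq t\}}\langle T\nabla\varphi_N,\nabla\varphi_N\rangle\leq\frac C{N^2}\sum_{j=1}^N4^{-j}\,4^{j+1}=\frac{4C}N.
\]
Let $Y=\varphi_N^2\,F'(\psi)\nabla\psi$. By (B1) and the Cauchy-Schwarz inequality for $T$, on $\{\psi<t\}$ we have
\begin{align*}
\tr(T\,DY)&\geq\varphi_N^2F''\langle T\nabla\psi,\nabla\psi\rangle+2\varphi_NF'\langle T\nabla\psi,\nabla\varphi_N\rangle+\alpha\,\varphi_N^2|F'|\,\sigma\\
&\geq\alpha\,\varphi_N^2|F'|\,\sigma-\frac{(F')^2}{F''}\langle T\nabla\varphi_N,\nabla\varphi_N\rangle.
\end{align*}
Here $(F')^2/F''\leq2t^4$, and $DY=0$ on $\{\psi\geq t\}$. Item 3 of Theorem~\ref{stress} now gives $\int\varphi_N^2|F'(\psi)|\,\sigma\leq C/N$. By Fatou's lemma, $\sigma=0$ almost everywhere on $\{\psi<t\}$. As $t$ is arbitrary, the assertion follows.
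\end{proof}

{\bf We now prove Theorem~\ref{general}.} Since $T\geq0$, Assertion~\ref{zero} implies that $T\Pi=0$. By item 2 of Theorem~\ref{stress}, $G\Pi=0$. As $G$ is symmetric, $D(\Pi c)=\Pi G=0$ almost everywhere. The map $c$ is locally Lipschitz and $W$ is connected, so $\Pi c$ is constant.

If $M$ lies in $k\geq n-1$ halfspaces with independent normals, we apply this to each choice of $n-1$ of them. It follows that $c(W)$ lies in an affine subspace $L$ of dimension $n+1-k$, orthogonal to all $k$ normals. Every $y\in W$ belongs to the ball $\B(c(y),\rho(y))\subset W$, whose radius is at most $1$. This proves item 1 of Theorem~\ref{general}, and item 2 follows because $M=\partial W$.\qed

\medskip
{\bf Finally, we prove Theorem~\ref{main}.} Here $L$ is a horizontal plane of symmetry, which we translate to $\{x_3=0\}$. By item 1 of Theorem~\ref{general}, each vertical line meets $W$ in a possibly empty open interval centered on $L$.

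Let $p\in M$. As in (A3), a limit of balls $\B(c(y_j),\rho(y_j))$ with $y_j\to p$ is a ball in $W$, tangent to $M$ at $p$, of some radius $r\in(0,1]$. Its center $p+r\nu(p)$ lies on $L$, so
\begin{equation}\label{height}
x_3(p)=-r\,\nu_3(p).
\end{equation}
Hence $M-L$ is transverse to the vertical lines, and each of its points is an endpoint of one of the above intervals. Thus each half of $M$ is a graph over an open subset of $L$.

Equation (\ref{height}) also gives $|x_3|\leq1$ on $M$. If equality holds at $p$, then $r=1$, and a unit sphere touches $M$ at $p$ from the mean convex side. By the maximum principle, $M$ is this sphere.\qed

\section{The proofs of Corollaries~\ref{hull} and~\ref{complete}.}\label{sec6}

Let $M$ be as in Corollary~\ref{hull}. Let $V$ be the linear span of the normals of all closed halfspaces that contain $M$, and let $k=\dim V\geq1$. These are exactly the closed halfspaces that contain $W$. By Theorem~\ref{general}, $W$ is a union of balls centered on an affine subspace $L=a+V^\perp$. Let $r\leq1$ be the supremum of their radii.

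For a unit vector $e$, the supremum of $\langle\cdot-a,e\rangle$ on $W$ is $r$ if $e\in V$, and is infinite otherwise. So the closed convex hull of $M$ is the closed $r$-neighborhood of $L$. If $k=3$, then $W$ is a ball. If $k=2$, then $M$ is a noncompact, embedded surface of revolution, hence a cylinder or an unduloid by Delaunay's classification. If $k=1$, then Theorem~\ref{main} gives the third alternative.

In each case, we may assume that $\{x_3=0\}$ is a plane of Alexandrov symmetry and that $|x_3|\leq1$ on $\overline W$. Let $\varphi=\varphi(x_1,x_2)\geq0$ be smooth with compact support. Formula (\ref{first}) with $X=(0,0,x_3\varphi)$ reads
\[
\int_M\Big(\varphi\,(1-\nu_3^2)-x_3\,\nu_3\langle\nu,\nabla\varphi\rangle\Big)=2\int_W\varphi\leq4\int_{\R^2}\varphi.
\]
Since each half of $M$ is a graph, $\int_M|\nu_3|\,u\leq2\int_{\R^2}u$ for every function $u(x_1,x_2)\geq0$. Therefore
\[
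\int_M\varphi\leq6\int_{\R^2}\varphi+2\int_{\R^2}|\nabla\varphi|.
\]
Letting $\varphi$ approximate the characteristic function of a disk, we obtain
\[
\mathrm{Area}\big(M\cap\{x_1^2+x_2^2\leq R^2\}\big)\leq6\pi R^2+4\pi R.
\]
Intrinsic balls of $M$ then also have at most quadratic area growth. A complete surface with this property is recurrent, by a theorem of Cheng and Yau~\cite{cy}. This proves Corollary~\ref{hull}.

Meeks and Tinaglia~\cite{mt2} proved that a connected, complete, embedded $H$-surface in $\R^3$ is proper if it has finite topology or positive injectivity radius. Corollary~\ref{complete} follows from this result.\qed

\end{document}
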